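\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newcommand*{\RR}{\mathbb{R}}
\DeclareMathOperator*{\PP}{\mathbb{P}}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\newcommand*{\calC}{\mathcal{C}}
\newcommand*{\calF}{\mathcal{F}}
\newcommand*{\calO}{\mathcal{O}}
\newcommand*{\calU}{\mathcal{U}}
\newcommand*{\A}{\mathtt{A}}
\newcommand*{\B}{\mathtt{B}}
\newcommand*{\shent}{\mathrm{H}}
\newcommand*{\h}{\mathrm{h}}
\newcommand*{\hrok}{\mathrm{h}^{\mathrm{Rok}}}
\newcommand*{\st}{\,:\,}
\newcommand*{\ball}[2]{\mathrm{B}(#1,#2)}
\let\mb\mathbf
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sens}{sens}
\DeclareMathOperator{\dft}{def}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\|}{\|}

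\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title{The $f$-invariant and the weak closure of factors of iid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $f$-invariant and its relative version count good models over random permutations. We ask which good models can be constructed. Local algorithms construct those of the weak limits of factors of iid, and we show that three much weaker requirements lead to the same class.

First, if the $f$-invariant of a process is within $\delta$ of the entropy of one coordinate, then each of its factors has edge marginals within $O(\sqrt{\delta}\log(1/\delta))$ of a factor of iid, whatever the alphabets and the factor map. Hence a free-group action whose $f$-invariant equals its Rokhlin entropy is weakly contained in a Bernoulli shift. Second, outside the weak closure of factors of iid, local algorithms succeed with exponentially small probability, at a rate which does not depend on their radius. Third, outside this closure, algorithms of sensitivity $n^{o(1)}$ fail with high probability. In particular, for every local optimization problem in the permutation model of random regular graphs, polynomials of degree $n^{o(1)}$ do no better than local algorithms.
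\end{abstract}

\tableofcontents

\section{Introduction, Main Results}

Throughout, $G$ is the free group on $s_1,\dots,s_r$, its identity is $e$, and $S^\pm=\{s_1^{\pm1},\dots,s_r^{\pm1}\}$. The Cayley tree has edges $\{g,sg\}$ for $s\in S^\pm$, and $\ball{g}{k}$ is a closed ball in this tree. Let $(X,\mu,T)$ be a probability-preserving $G$-system. An \emph{observable} is a measurable map $\alpha\colon X\to\A$; it is \emph{finite} if $\A$ is finite. For $H\subseteq G$ put $\alpha^H(x)=(\alpha(T_gx))_{g\in H}$, and write $\alpha^k$ for $\alpha^{\ball{e}{k}}$. If $\alpha^G$ determines $x$ almost surely, then $\alpha$ is a \emph{generator}.

For a countably valued observable $\beta$ with finite Shannon entropy $\shent_\mu(\beta)$, Bowen \cite{Bow10a} defined
\begin{align*}
F_\mu(T,\beta)&=(1-2r)\shent_\mu(\beta)+\sum_{i=1}^r\shent_\mu(\beta^{\{e,s_i\}}),\\
f_\mu(T,\beta)&=\inf_k F_\mu(T,\beta^k).
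\end{align*}
He proved that all generators of finite entropy give the same value $f_\mu(T)$. Logarithms are natural.

The $f$-invariant has a combinatorial meaning. Given $\sigma\in\Hom(G,\Sym(n))$ and $\mb x\in\A^n$, let $P^\sigma_{\mb x}\in\Prob(\A^G)$ be the law of $(\mb x_{\sigma(g)v})_{g\in G}$ for a uniformly random $v\in[n]$. For $\calO\subseteq\Prob(\A^G)$ let
\[ \Omega(\sigma,\calO)=\{\mb x\in\A^n\st P^\sigma_{\mb x}\in\calO\}. \]
When $\calO$ is a small weak$^*$ neighborhood of $\nu$, these labelings are the \emph{good models} for $\nu$. Unless we say otherwise, $\sigma$ is uniformly random. Bowen \cite{Bow10b} showed that for finite $\alpha$
\begin{equation}
\label{eqn:bowen}
f_\mu(T,\alpha)=\inf_{\calO\ni\alpha^G_*\mu}\limsup_{n\to\infty}\frac1n\log\EE_\sigma\abs{\Omega(\sigma,\calO)},
\end{equation}
where $\calO$ ranges over open sets. Shriver \cite{Shr20} proved the corresponding formula for the relative $f$-invariant. There $\sigma$ is drawn from a stochastic block model, in which a good model for a second observable has been planted.

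\bigbreak

These formulas count good models but do not produce any. The basic way to produce one is to put independent labels on $[n]$ and apply a local rule. A \emph{factor of iid} is a measure $\alpha^G_*\mu$, where $\alpha$ is an observable on the Bernoulli shift $[0,1]^G$. For a compact metric space $\A$ let
\[ \calF(\A)\subseteq\Prob(\A^G) \]
be the weak$^*$ closure of the factors of iid. Local rules produce good models for exactly these measures. A system is \emph{weakly contained in a Bernoulli shift} if $\alpha^G_*\mu\in\calF(\A)$ for all of its finite observables.

Gamarnik and Sudan \cite{GS17} found that random regular graphs carry labelings which no local rule can imitate. Their obstruction, an overlap gap, is robust: where it is present it also defeats stronger kinds of algorithm. But it has to be found separately in each problem. We prove that \emph{every} failure of local rules is robust, in three senses.

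\bigbreak

The first sense concerns entropy. Call
\[ \shent_\mu(\beta)-f_\mu(T,\beta)\geq0 \]
the \emph{deficit} of $\beta$. It vanishes for iid processes. It is also the price of planting: the block models of \cite{Shr20} condition the uniform law on an event whose probability decays at this exponential rate. Let $d_0^*(\nu,\rho)$ be the sum over $i\in[r]$ of the total variation distances between the marginals of $\nu$ and $\rho$ on $\{e,s_i\}$.

\begin{mainthm}
\label{thm:A}
Let $\beta$ be an observable of finite entropy with
\[ \shent_\mu(\beta)-f_\mu(T,\beta)\leq\delta,\qquad 0<\delta\leq\tfrac14 . \]
Then for every finite observable $\alpha$ which is a measurable function of $\beta^G$ there is a factor of iid $\rho$ such that
\[ d_0^*(\alpha^G_*\mu,\rho)\leq r\sqrt\delta\,\big(3+2\log\tfrac1\delta\big). \]
\end{mainthm}

The bound depends neither on the alphabets nor on the way $\alpha$ is computed. Since $\alpha$ may read far more than $1/\delta$ coordinates, replacing $\beta^G$ by an iid process can change its law completely. The proof builds a different factor map.

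The \emph{Rokhlin entropy} $\hrok_\mu(T)$ is the infimum of $\shent_\mu(\beta)$ over countably valued generators; see \cite{Sew19}. For a sequence $\Sigma=(\sigma_n)$ of homomorphisms and a finite generator $\alpha$, the \emph{sofic entropy} $\h_\Sigma(\mu,T)$ is the right-hand side of \eqref{eqn:bowen} with $\abs{\Omega(\sigma_n,\calO)}$ in place of the expectation. How these entropies compare is a basic question of the subject \cite{Bow20}. Theorem \ref{thm:A} shows that their agreement forces a strong structural property.

\begin{cor}
\label{cor:rokhlin}
\
\begin{enumerate}
\item If $\hrok_\mu(T)$ is finite and equals $f_\mu(T)$, then the system is weakly contained in a Bernoulli shift.
\item A system with a finite generator and zero Rokhlin entropy is weakly contained in a Bernoulli shift if and only if $f_\mu(T)=0$.
\item For almost every sequence $\Sigma$ of uniformly random homomorphisms, every system which has a finite generator and is not weakly contained in a Bernoulli shift satisfies $\h_\Sigma(\mu,T)<\hrok_\mu(T)$.
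\end{enumerate}
\end{cor}

\bigbreak

The second sense concerns local rules which succeed only rarely. A \emph{block code} is a map $\phi\colon\B^{\ball{e}{k}}\to\A$, for some finite $\B$ and some $k$. It turns $\mb y\in\B^n$ into the labeling
\[ \phi^\sigma(\mb y)_v=\phi\big((\mb y_{\sigma(g)v})_{g\in\ball{e}{k}}\big). \]
For $\calO\subseteq\Prob(\A^G)$ let $\dft(\calO)$ be the infimum of the deficits of those finite observables $\beta$, on any system, for which some function $\alpha$ of $\beta^G$ has $\alpha^G_*\mu\in\calO$.

\begin{mainthm}
\label{thm:B}
Let $\A$ be finite and let $\nu\in\Prob(\A^G)$ be shift-invariant. Then
\[ \inf_{\calO\ni\nu}\,\sup_\phi\,\limsup_{n\to\infty}\frac1n\log\max_{\mb y}\PP_\sigma\big(\phi^\sigma(\mb y)\in\Omega(\sigma,\calO)\big)=-\sup_{\calO\ni\nu}\dft(\calO), \]
where $\phi$ ranges over all block codes. This number is zero if and only if $\nu\in\calF(\A)$.
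\end{mainthm}

The formula follows quickly from \eqref{eqn:bowen}; the content is in the last sentence. If $\calC$ is closed and disjoint from $\calF(\A)$, then by compactness there is one $c>0$ such that every block code lands in $\Omega(\sigma,\calC)$ with probability at most $\exp(-3cn)$ for all large $n$. Bounded difference inequalities would only give a rate which tends to zero as the radius grows. It follows that block codes still fail if $\mb y$ may be picked from a list of $\exp(cn)$ labelings after $\sigma$ is seen. They also fail if $\sigma$ has any law bounded by $\exp(cn)$ times the uniform one, such as a block model of deficit less than $c$.

\bigbreak

The third sense concerns algorithms which are not local at all. For $s\in S^\pm$ and $a,u\in[n]$, the \emph{switch} $\sigma[s,a,u]$ is the homomorphism obtained by replacing $\sigma(s)$ with $\sigma(s)\circ(a\ u)$ and keeping the other generators. The \emph{sensitivity} of a map $\mb x\colon\Hom(G,\Sym(n))\to(\RR^d)^n$ is
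\[ \sens(\mb x)=\sum_{s\in S^\pm}\EE_{\sigma,a,u}\sum_{v\in[n]}\abs[\big]{\mb x(\sigma)_v-\mb x(\sigma[s,a,u])_v}^2, \]
with $a,u$ independent and uniform. For a finite alphabet this is, up to constants, the expected number of labels changed by one random switch; compare \cite{VY21}. No limit is placed on the time needed to compute $\mb x$.

\begin{mainthm}
\label{thm:C}
Let $K\subset\RR^d$ be compact, and let $\calC\subset\Prob(K^G)$ be closed and disjoint from $\calF(K)$. There is $\gamma>0$ such that for all maps $\mb x_n\colon\Hom(G,\Sym(n))\to K^n$ with $\sens(\mb x_n)\leq n^\gamma$,
\[ \lim_{n\to\infty}\PP_\sigma\big(\mb x_n(\sigma)\in\Omega(\sigma,\calC)\big)=0. \]
\end{mainthm}

Randomized algorithms are covered by fixing their seeds. The main examples are polynomials in the variables $\mb 1\{\sigma(s_i)a=b\}$, which are a standard test class for efficient algorithms.

\begin{cor}
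\label{cor:poly}
Let $\A\subset\RR^d$ be finite, and let $\calC\subset\Prob(\A^G)$ be closed and disjoint from $\calF(\A)$. There is $\gamma>0$ with the following property. If $\mb p_n\colon\Hom(G,\Sym(n))\to(\RR^d)^n$ has coordinates of degree at most $n^\gamma$ and $\EE\norm{\mb p_n}_2^2\leq n^{1+\gamma}$, then
\[ \lim_{n\to\infty}\PP_\sigma\big(\norm{\mb p_n(\sigma)-\mb x}_2^2\leq\gamma n\text{ for some }\mb x\in\Omega(\sigma,\calC)\big)=0. \]
\end{cor}

In the other direction, $\phi^\sigma(\mb y)$ is a polynomial of bounded degree. Consider maximum cut, minimum bisection, maximum independent set, or any other problem whose objective and constraints are given by local statistics. For each fixed $r$, polynomials of degree $n^{o(1)}$ reach exactly the same asymptotic value as local rules.

\subsection{Earlier work}

The set $\calF(\A)$ is central to the limit theory of sparse graphs \cite{HLS14,Lyo17}. The corresponding actions are the smallest free actions in the order of weak containment \cite{AW13}. The entropy inequalities known to hold on $\calF(\A)$ are necessary conditions for membership \cite{Bow10b,BS18}. The entropy criteria of \cite{BBS22,Shr23} are sufficient for good models to exist over a typical $\sigma$, but they do not give local rules. Sufficient conditions for membership have mostly come from constructions for particular models, such as the free Ising state \cite{NSZ22,OAI26}. Parity-check shifts which have good models and are not weakly contained in a Bernoulli shift appear in \cite{ABS23}.

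Overlap gaps were used against low-degree polynomials by Gamarnik, Jagannath and Wein \cite{GJW20}. For independent sets, Wein \cite{Wei22} matched the threshold for local rules found by Rahman and Vir\'ag \cite{RV17}, in the limit of large vertex degree. Huang and Sellke \cite{HS25} determined the threshold for Lipschitz algorithms in mean field spin glasses. Montanari and Wein \cite{MW22} showed that polynomials of constant degree do no better than message passing in a dense estimation problem. We know of no earlier comparison with local rules which holds for every problem and for growing polynomial degree.

Our proof of Theorem \ref{thm:A} borrows a plan from the parallel repetition theorem \cite{Raz98,Hol09}: conditioning of small total cost changes the view from a single coordinate only slightly. It also uses the rectangle property of communication protocols \cite{KN97}, in the form known as the dynamic cavity method \cite{KM11}. The proof of Theorem \ref{thm:C} uses an inequality of Enflo \cite{Enf69}.

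We leave two questions open. One is the converse of Corollary \ref{cor:rokhlin}(1) at positive entropy. The other is whether Theorem \ref{thm:C} holds for every sensitivity $o(n)$. Our exponent $\gamma$ depends on $\calC$, and in problems with a known overlap gap that method can exclude larger degrees than ours.

\subsection*{Organization}
Section \ref{sec:fiid} reduces membership in $\calF(\A)$ to edge marginals, and Section \ref{sec:F} writes the deficit as a sum of nonnegative terms. Section \ref{sec:machines} introduces the message-passing machines used in Section \ref{sec:pfA} to prove Theorem \ref{thm:A}. Theorem \ref{thm:B} is deduced in Section \ref{sec:pfB}. Sections \ref{sec:planting} and \ref{sec:pfC} prove Theorem \ref{thm:C} and can be read on their own. Section \ref{sec:adapter} contains the construction behind Lemma \ref{lem:adapter}.

\section{Factors of iid}
\label{sec:fiid}

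A finite observable which is a function of $\beta^G$ agrees with a function of some $\beta^k$ outside a set of arbitrarily small measure. Similarly, for finite $\A$, the images of finite-alphabet iid processes under block codes are dense in $\calF(\A)$. A uniformly random $\sigma$ is locally a tree at most vertices. So, by Chebyshev's inequality, applying such a code to iid labels gives
\begin{equation}
\label{eqn:modelsexist}
\PP_\sigma\big(\Omega(\sigma,\calO)\neq\varnothing\big)\to1\qquad\text{for each open $\calO$ which meets }\calF(\A).
\end{equation}

The next lemma explains why it is enough to control edge marginals. Its proof is a version of an argument in \cite[Section 2]{Shr20}.

\begin{lemma}
\label{lem:edges}
Let $\A$ be finite and let $\alpha_j$ be $\A$-valued observables on systems $(X_j,\mu_j,T_j)$, with $(\alpha_j)^G_*\mu_j\to\nu$. Suppose that for every $k$ there are factors of iid $\rho_j$ with
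\[ \varepsilon_j\coloneqq d_0^*\big((\alpha_j^k)^G_*\mu_j,\rho_j\big)\to0. \]
Then $\nu\in\calF(\A)$.
\end{lemma}
\begin{proof}
Let $(Z_g)_{g\in G}$ have law $\rho_j$, so that $Z_g\in\A^{\ball{e}{k}}$. Call the edge $\{g,sg\}$ consistent if $Z_{sg}(h)=Z_g(hs)$ whenever $h,hs\in\ball{e}{k}$. Under $(\alpha_j^k)^G_*\mu_j$ all edges are consistent, so under $\rho_j$ each edge fails with probability at most $\varepsilon_j$. If every edge of $\ball{e}{k}$ is consistent, then following the path from $e$ to $g$ shows that $Z_e(g)=Z_g(e)$ for all $g\in\ball{e}{k}$. The process $(Z_g(e))_{g\in G}$ is a factor of iid. Its marginal on $\ball{e}{k}$ is therefore within $\abs{\ball{e}{k}}\varepsilon_j$ of the law of $\alpha_j^k$. Let $j\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Properties of the Deficit}
\label{sec:F}

Let $\beta$ have finite entropy. For $s\in S^\pm$ and $j\geq0$ put
\[ \Delta_s^j=\ball{e}{j}\cup\ball{s}{j},\qquad b_j=\shent_\mu(\beta^j),\qquad c_j(s)=\shent_\mu\big(\beta^{\Delta_s^j}\big), \]
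with $\Delta_s^{-1}=\varnothing$ and $c_{-1}(s)=0$. By invariance $c_j(s)=c_j(s^{-1})$. Define
\begin{align*}
u_j(s)&=2b_j-c_{j-1}(s)-c_j(s),\\
v_j&=\sum_{s\in S^\pm}\big(c_j(s)-b_j\big)-(b_{j+1}-b_j).
\end{align*}

\begin{lemma}
\label{lem:deficit}
The numbers $u_j(s)$ and $v_j$ are nonnegative, and
\[ \shent_\mu(\beta)-f_\mu(T,\beta)=\sum_{j\geq0}\Big(v_j+\sum_{i=1}^ru_j(s_i)\Big). \]
\end{lemma}
\begin{proof}
The balls $\ball{e}{j}$ and $\ball{s}{j}$ have union $\Delta_s^j$ and intersection $\Delta_s^{j-1}$, so $u_j(s)\geq0$ by submodularity of entropy. The sets $\Delta_s^j$ cover $\ball{e}{j+1}$, so $v_j\geq0$ by subadditivity of entropy conditioned on $\beta^j$. Expanding the definitions gives
\begin{align*}
\shent_\mu(\beta)-F_\mu(T,\beta)&=\sum_{i=1}^ru_0(s_i),\\
F_\mu(T,\beta^j)-F_\mu(T,\beta^{j+1})&=v_j+\sum_{i=1}^ru_{j+1}(s_i).
\end{align*}
Now sum over $j$.
\end{proof}

\section{Machines}
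\label{sec:machines}

Fix $m\geq0$. A \emph{machine} has finitely many ports and a private random seed, and works in rounds $0,\dots,m$. In each round it first sends a symbol through each port and then receives a symbol through each port. What it sends is a measurable function of its seed and of the symbols received in earlier rounds. Symbols lie in countable sets, which may depend on the port, the direction and the round.

Machines with independent seeds can be wired together port to port. A finite wired collection is again a machine, whose ports are the unwired ones.

The \emph{history} at a port is the list of symbols exchanged there in the completed rounds. A machine with one port has \emph{behavior} $q$ if, when it is fed any fixed sequence of symbols, its next symbol given the history $h$ has law $q(\,\cdot\mid h)$. Every one-port machine has a behavior, chosen arbitrarily on histories of probability zero. Conversely every family of laws $q(\,\cdot\mid h)$ is the behavior of some machine.

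\begin{lemma}
\label{lem:replace}
Wire a one-port machine $M$ to a one-port machine $M'$. The joint law of the history and the seed of $M'$ depends on $M$ only through its behavior.
\end{lemma}
\begin{proof}
A given history occurs if and only if each machine sends its own half of that history when it is fed the other half. These are conditions on independent seeds, and the probability of the condition on $M$ is determined by its behavior.
\end{proof}

In particular, if the two behaviors are $p$ and $q$, the complete history has law
\[ (p\otimes q)(x_0,y_0,\dots,x_m,y_m)=\prod_{j=0}^mp(x_j\mid h_j)\,q(y_j\mid h_j), \]
where $h_j=(x_0,y_0,\dots,x_{j-1},y_{j-1})$.

An \emph{adapter} is a device with its own seed, placed on the wire between an inner and an outer machine. In each round it takes the inner machine's symbol and gives some symbol to the outer machine, and likewise in the other direction. In each direction its choice may depend on the symbol being relayed, on its seed and on earlier rounds. An adapter together with either machine is thus a machine. A run is \emph{transparent} if no symbol is altered.

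\begin{lemma}
\label{lem:adapter}
Let $p$ be a behavior for the outer machine, and let $\kappa,q$ be behaviors for the inner machine. Suppose that $\norm{p\otimes\kappa-p\otimes q}_{\TV}\leq\theta$, where $0<\theta\leq1$. There is an adapter such that:
\begin{enumerate}
\item together with an outer machine of behavior $p$, it has behavior $p$;
\item together with an inner machine of behavior $\kappa$, it has behavior $q$;
\item between two such machines, the run is transparent with probability at least $1-\theta(1+\log\frac1\theta)$.
\end{enumerate}
\end{lemma}

The first two conclusions are exact, and the third does not involve $m$. We prove the lemma in Section \ref{sec:adapter}.

\section{Proof of Theorem \ref{thm:A}}
\label{sec:pfA}

Write $Y_g=\beta\circ T_g$. Choose $m$ and a function $\phi$ such that $\mu(\alpha\neq\phi\circ\beta^m)\leq\sqrt\delta/4$.

Each vertex could learn the values of $Y$ near it by exchanging one sphere per round with its neighbors. A small deficit means that a single vertex can hardly tell these neighbors from independent simulations. We use adapters to make a vertex, seen from one side, behave exactly like such a simulation. Then errors do not accumulate along the tree.

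\subsection{One vertex}

For $s\in S^\pm$ let $\Lambda_s^j$ be the set of reduced words of length $j$ which do not end in $s$. Then $\Lambda_{s^{-1}}^js$ is the set of reduced words of length $j+1$ which end in $s$.

Define a machine $M$ with ports indexed by $S^\pm$, which fills in an array $Z=(Z_g)_{g\in\ball{e}{m+1}}$. It first samples $Z_e$ from the law of $Y_e$. In round $j$, at port $s$, it sends $(Z_g)_{g\in\Lambda_s^j}$ and records the symbol it receives as $(Z_{gs})_{g\in\Lambda_{s^{-1}}^j}$.

Before round $j$ the history at port $s$ is the restriction of $Z$ to $\Delta_s^{j-1}$. Adding the symbol sent in round $j$ enlarges this set to $\ball{e}{j}$. Adding the symbol received instead enlarges it to $\ball{s}{j}$.

Let $q_s$ be the behavior given by the conditional laws of $(Y_g)_{g\in\Lambda_s^j}$ given $Y$ on $\Delta_s^{j-1}$, chosen arbitrarily on null histories. Let $p_s$ be $q_{s^{-1}}$, regarded as the behavior of a machine at the other end of port $s$. By invariance, $p_s$ gives the conditional laws of $(Y_{gs})_{g\in\Lambda_{s^{-1}}^j}$ given $Y$ on $\Delta_s^{j-1}$.

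Let $\mb P$ be the law of $Y$ on $\ball{e}{m+1}$. Let $\mb Q$ be the law of $Z$ when each port $s$ of $M$ is wired to an independent machine of behavior $p_s$. Write $\mb P_s,\mb Q_s$ for their marginals on $\Delta_s^m$, which are laws of complete histories at port $s$.

\begin{lemma}
\label{lem:onevertex}
We have $\norm{\mb P-\mb Q}_{\TV}\leq\sqrt\delta$, and $\norm{\mb Q_s-p_s\otimes q_s}_{\TV}\leq2\sqrt\delta$ for all $s\in S^\pm$.
\end{lemma}
\begin{proof}
The $\mb Q$-probability of an array is the probability of its entry at $e$ times the $p_s$-probabilities of all the received symbols. Under $\mb P$, the negative logarithm of the factor for port $s$ and round $j$ has mean $b_j-c_{j-1}(s)$. So by Lemma \ref{lem:deficit} the relative entropy satisfies
\begin{align*}
\KL(\mb P\,\|\,\mb Q)&=\sum_{j=0}^m\Big(\sum_{s\in S^\pm}\big(b_j-c_{j-1}(s)\big)-(b_{j+1}-b_j)\Big)\\
&=\sum_{j=0}^m\Big(v_j+\sum_{s\in S^\pm}u_j(s)\Big)\leq2\delta.
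\end{align*}
In the same way
\[ \KL(\mb P_s\,\|\,p_s\otimes q_s)=\sum_{j=0}^m2\big(b_j-c_{j-1}(s)\big)-c_m(s)=\sum_{j=0}^mu_j(s)\leq\delta. \]
Both claims follow from Pinsker's inequality $\norm{\cdot}_{\TV}\leq\sqrt{\KL/2}$ and the triangle inequality.
\end{proof}

Wire each port $t\neq s$ of $M$ to a machine of behavior $p_t$, and let $\kappa_s$ be the behavior of the resulting one-port machine. Then $\mb Q_s=p_s\otimes\kappa_s$. So Lemma \ref{lem:adapter} applies to $p_s,\kappa_s,q_s$ with $\theta=2\sqrt\delta$. Let $\widetilde M$ be the machine $M$ with the resulting adapter on each of its ports.

\begin{lemma}
\label{lem:fixedpoint}
If each port $t\neq s$ of $\widetilde M$ is wired to a machine of behavior $p_t$, the result has behavior $q_s$. If port $s$ is also wired to a machine of behavior $p_s$, then $Z$ has law $\mb Q$, and each adapter is transparent with probability at least $1-\theta(1+\log\frac1\theta)$.
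\end{lemma}
\begin{proof}
By Lemma \ref{lem:adapter}(1) and Lemma \ref{lem:replace}, an adapter followed by a machine of behavior $p_t$ may be replaced by a machine of behavior $p_t$. Making this replacement at all ports $t\neq s$ shows that the inner machine of the adapter at $s$ has behavior $\kappa_s$. Now apply parts (2) and (3) of Lemma \ref{lem:adapter}. Making the replacement at every port shows that $Z$ has law $\mb Q$.
\end{proof}

\subsection{The whole tree}

Place an independent copy of $\widetilde M$ at each $g\in G$, and wire port $s$ of $g$ to port $s^{-1}$ of $sg$. Let $Z^g$ be the array filled in at $g$. It depends only on the seeds in $\ball{g}{m+1}$, by the same rule for all $g$. So the law $\rho$ of the process
\[ \xi_g=\phi\big((Z^g_h)_{h\in\ball{e}{m}}\big) \]
is a factor of iid.

Nothing that happens at $e$ depends on the machines at distance $m+2$ or more. Remove the machines beyond that distance. Replace each machine at distance $m+2$ by a one-port machine of behavior $q_t$, where $t$ is its port facing $e$. Its neighbor then sees behavior $p_{t^{-1}}$ at port $t^{-1}$. By Lemma \ref{lem:fixedpoint} and induction inward, every branch has behavior $q_t$ at its port $t$ facing $e$. Thus the ports $s$ of $e$ are wired to independent machines of behaviors $p_s$, and the second half of Lemma \ref{lem:fixedpoint} applies at $e$. By invariance it applies at every vertex.

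Fix $s\in S^\pm$. If both adapters on the edge $\{e,s\}$ are transparent, then the two copies of $M$ have the same history on that edge. This gives $Z^s_h=Z^e_{hs}$ for all $h\in\ball{e}{m}$, and so
\[ (\xi_e,\xi_s)=\Big(\phi\big((Z^e_h)_{h\in\ball{e}{m}}\big),\ \phi\big((Z^e_{hs})_{h\in\ball{e}{m}}\big)\Big). \]
The array $Z^e$ has law $\mb Q$, which is within $\sqrt\delta$ of $\mb P$. By the choice of $\phi$, the law of $(\xi_e,\xi_s)$ is therefore within
\[ 2\theta\big(1+\log\tfrac1\theta\big)+\sqrt\delta+\tfrac12\sqrt\delta=\sqrt\delta\,\big(\tfrac{11}2-4\log2+2\log\tfrac1\delta\big)\leq\sqrt\delta\,\big(3+2\log\tfrac1\delta\big) \]
of the law of $\alpha^{\{e,s\}}$. Summing over $s=s_1,\dots,s_r$ proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:rokhlin}}

For (1), there are generators $\beta_j$ with $\shent_\mu(\beta_j)\to f_\mu(T)=f_\mu(T,\beta_j)$. Let $\alpha$ be any finite observable. Each $\alpha^k$ is a function of each $\beta_j^G$, so Theorem \ref{thm:A} verifies the hypothesis of Lemma \ref{lem:edges} with $\alpha_j=\alpha$.

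For (2), one direction is part (1). Conversely, weak containment gives $f_\mu(T)\geq0$ by \eqref{eqn:bowen} and \eqref{eqn:modelsexist}, while $f_\mu(T)\leq\hrok_\mu(T)=0$ by Lemma \ref{lem:deficit}.

For (3), fix a countable base of open sets for each alphabet size. By Markov's inequality and the Borel--Cantelli lemma, almost surely each of these sets satisfies $\abs{\Omega(\sigma_n,\calO)}\leq n^2\EE_\sigma\abs{\Omega(\sigma,\calO)}$ for all large $n$. On this event \eqref{eqn:bowen} gives $\h_\Sigma(\mu,T)\leq f_\mu(T)$ for all systems with a finite generator. Part (1) gives $f_\mu(T)<\hrok_\mu(T)$. \qed

\section{Proof of Theorem \ref{thm:B}}
\label{sec:pfB}

A block code $\phi$ induces a continuous map $\phi_*\colon\Prob(\B^G)\to\Prob(\A^G)$, and $P^\sigma_{\phi^\sigma(\mb y)}=\phi_*P^\sigma_{\mb y}$. Write
\[ L(\phi,\calO)=\limsup_{n\to\infty}\frac1n\log\max_{\mb y}\PP_\sigma\big(\phi^\sigma(\mb y)\in\Omega(\sigma,\calO)\big). \]
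For invariant $\lambda\in\Prob(\B^G)$, let $\shent(\lambda)$ and $f(\lambda)$ refer to the coordinate at $e$.

\subsection{Upper bound}

Let $\calO'$ be an open neighborhood of $\nu$ whose closure lies in $\calO$. Fix $\phi$, a real number $c\leq\dft(\calO)$, and $\varepsilon>0$. The invariant measures $\lambda$ with $\phi_*\lambda\in\overline{\calO'}$ form a compact set, and each has $f(\lambda)\leq\shent(\lambda)-c$. By \eqref{eqn:bowen}, each has a neighborhood $\calU$ such that
\[ \EE_\sigma\abs{\Omega(\sigma,\calU)}\leq\exp\big(n(\shent(\lambda)-c+\varepsilon)\big) \]
for large $n$, and on which the entropy of the marginal at $e$ exceeds $\shent(\lambda)-\varepsilon$.

The probability that $\mb y\in\Omega(\sigma,\calU)$ is unchanged when the entries of $\mb y$ are rearranged. If it is nonzero, then $\mb y$ has at least $\exp(n(\shent(\lambda)-\varepsilon-o(1)))$ rearrangements. So this probability is at most $\exp(-n(c-2\varepsilon-o(1)))$. Finitely many of the sets $\calU$ cover the compact set. Hence $L(\phi,\calO')\leq-\dft(\calO)$ for every $\phi$.

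\subsection{Lower bound}

Let $\calO$ be open, and let $\beta,\alpha$ be as in the definition of $\dft(\calO)$. Put $\lambda=\beta^G_*\mu$. Approximating $\alpha$ gives a block code $\phi$ with $\phi_*\lambda\in\calO$. Take a neighborhood $\calU$ of $\lambda$ with $\phi_*\calU\subseteq\calO$, on which the entropy of the marginal at $e$ is less than $\shent(\lambda)+\varepsilon$. By \eqref{eqn:bowen},
\[ \limsup_{n\to\infty}\frac1n\log\sum_{\mb y}\PP_\sigma\big(\mb y\in\Omega(\sigma,\calU)\big)\geq f(\lambda). \]
At most $\exp(n(\shent(\lambda)+\varepsilon+o(1)))$ terms of the sum are nonzero. So $L(\phi,\calO)\geq f(\lambda)-\shent(\lambda)$, and therefore $\sup_\phi L(\phi,\calO)\geq-\dft(\calO)$. This proves the formula.

\subsection{When the exponent vanishes}

If $\nu\in\calF(\A)$, then every neighborhood $\calO$ of $\nu$ contains the image of a finite-alphabet iid process under a block code, so $\dft(\calO)=0$.

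Conversely, suppose that $\dft(\calO)=0$ for all neighborhoods of $\nu$. Then there are observables $\beta_j$ with deficits tending to zero, and functions $\alpha_j$ of $\beta_j^G$ with $(\alpha_j)^G_*\mu_j\to\nu$. Apply Theorem \ref{thm:A} to each $\alpha_j^k$, and then apply Lemma \ref{lem:edges}. \qed

\section{Planting Lemmas}
\label{sec:planting}

In this section we fix a map $\mb x\colon\Hom(G,\Sym(n))\to K^n$ and put $D=\sens(\mb x)$. Implied constants depend only on $r$ and $K$.

A \emph{forest} will mean a finite subgraph of the disjoint union of two copies of the Cayley tree; isolated vertices are allowed. Give the vertices of both trees iid uniform labels $\ell(g)\in[n]$, independent of $\sigma$. A homomorphism $\tau$ is \emph{compatible} with a forest $E$ if $\tau(s)\ell(g)=\ell(sg)$ for every edge $\{g,sg\}$ of $E$.

To \emph{plant} the edge $\{g,sg\}$ in $\tau$ is to replace $\tau$ by
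\[ \tau\big[s,\ \ell(g),\ \tau(s)^{-1}\ell(sg)\big]. \]
The result does not depend on which endpoint is called $g$. If $\ell$ is injective on $E$, let $\sigma_E$ be obtained by planting all edges of $E$ in $\sigma$. Otherwise let $\sigma_E=\sigma$.

\begin{lemma}
\label{lem:plant}
Let $E$ be a forest with at most $N$ vertices.
\begin{enumerate}
\item The order in which the edges are planted does not matter. Given labels which are injective on $E$, the homomorphism $\sigma_E$ is uniform among those compatible with $E$.
\item If $g_1,\dots,g_c$ lie in different components of $E$, then $(\sigma_E,\ell(g_1),\dots,\ell(g_c))$ is within total variation distance $O(N^2/n)$ of uniform on $\Hom(G,\Sym(n))\times[n]^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$, and choose a permutation $\pi$ with $\pi\ell(g)=\ell(s_ig)$ for all edges $\{g,s_ig\}$ of $E$. Planting such an edge removes $\ell(g)$ from its cycle in $\pi^{-1}\sigma(s_i)$ and makes it a fixed point. These removals commute, and they turn a uniform permutation into a uniform permutation of the remaining points. This proves (1).

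For (2) we may assume that every component contains some $g_i$. A tuple $(\tau,v_1,\dots,v_c)$ determines a labeling of $E$, which gives the label $\tau(w)v_i$ to the vertex $wg_i$ of the $i$th component. All injective labelings have the same number of compatible homomorphisms. So, conditioned on injectivity of $\ell$, our tuple is uniform among the tuples whose labeling is injective.

The labels $\ell$ fail to be injective with probability $O(N^2/n)$. The same is true for the labeling determined by a uniform tuple. Indeed, reveal it one vertex at a time. Until the first collision, each new label is uniform on a set of at least $n-N$ points.
\end{proof}

For $w\in G$ and $t\in S^\pm$ define
\[ I(w,t)=\EE_{\sigma,v,u}\abs[\big]{\mb x(\sigma)_v-\mb x(\sigma[t,\sigma(w)v,u])_v}^2. \]
This measures the influence on a vertex of the edge at position $(w,t)$ relative to it. If $\abs{\ball{e}{j}}\leq N$, then the points $\sigma(w)v$ for $w\in\ball{e}{j}$ are distinct except with probability $O(N^2/n)$. When they are distinct, a sum over $w$ is bounded by a sum over $[n]$. Hence
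\begin{equation}
\label{eqn:totalinfluence}
\sum_{w\in\ball{e}{j}}\ \sum_{t\in S^\pm}I(w,t)\leq D+O(N^3/n).
\end{equation}

\begin{lemma}
\label{lem:leaves}
Let the forest $E'$ have at most $N$ vertices. Suppose it is obtained from $E$ by adding edges $\{g_j,t_jg_j\}$, where each $g_j$ is in $E$ and the vertices $t_jg_j$ are new and distinct. Then for each vertex $g$ of $E$
\[ \EE\abs[\big]{\mb x(\sigma_E)_{\ell(g)}-\mb x(\sigma_{E'})_{\ell(g)}}^2\leq\sum_jI_j+O(N^3/n). \]
Here $I_j=I(g_jg^{-1},t_j)$ if $g_j$ and $g$ are in the same component of $E$, and $I_j=D/n$ otherwise.
\end{lemma}
\begin{proof}
We use Enflo's inequality in the following form. If $V_j$ are finitely many commuting unitary involutions of a Hilbert space, then
\begin{equation}
\label{eqn:enflo}
\norm[\Big]{z-\prod_jV_jz}^2\leq\sum_j\norm{z-V_jz}^2.
\end{equation}
This is clear on each joint eigenspace, and these spaces are orthogonal.

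Put $\tau=\sigma_E$, $a_j=\ell(g_j)$, $b_j=\ell(t_jg_j)$ and $u_j=\tau(t_j)^{-1}b_j$. Given $\tau$ and the labels on $E$, the $b_j$ are iid uniform, and so are the $u_j$. Outside an event of probability $O(N^2/n)$, the labels on $E$ are distinct and the sets $\{u_j,b_j\}$ are disjoint from each other and from these labels. In that case planting one new edge does not change $\tau(t_j)^{-1}b_j$ for any other new edge. So $\sigma_{E'}$ is obtained from $\tau$ by performing all the switches $[t_j,a_j,u_j]$.

Now condition on distinct labels on $E$, and on values of the $u_j$ which are distinct and avoid these labels. Then $\tau$ is uniform among the homomorphisms compatible with $E$. Each switch $[t_j,a_j,u_j]$ is an involution of this set. These switches commute. Indeed, those with the same $t_j$ multiply by disjoint transpositions, and those with inverse $t_j$ multiply on opposite sides. So \eqref{eqn:enflo} applies to the function $\tau\mapsto\mb x(\tau)_{\ell(g)}$. Averaging over the conditioning and using that $K$ is bounded, we find that the left-hand side in the lemma is at most
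\[ \sum_j\EE\abs[\big]{\mb x(\tau)_{\ell(g)}-\mb x(\tau[t_j,a_j,u_j])_{\ell(g)}}^2+O(N^2/n). \]

Apply Lemma \ref{lem:plant}(2) to each term. If $g_j$ is in the component of $g$, then $a_j=\tau(g_jg^{-1})\ell(g)$ whenever the labels on $E$ are distinct. So the term is $I(g_jg^{-1},t_j)+O(N^2/n)$. Otherwise $(\tau,\ell(g),a_j)$ is nearly uniform, and the term is at most $D/n+O(N^2/n)$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}
\label{sec:pfC}

Each vertex of the tree will plant part of its neighborhood in $\sigma$, run the algorithm, and read the output at its own label. Adjacent vertices plant different sets of edges, and the difference may have large influence. We therefore plant only the cluster of the vertex in a percolation with parameter $\lambda$ close to $1$. This spoils few vertices, but it multiplies the total influence at distance $R$ by about $\lambda^R$.

\subsection{The factor of iid}

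The sets $\calC$ and $\calF(K)$ are compact and disjoint. So there are $k$, $\varepsilon>0$, and finitely many Lipschitz functions $\psi\colon K^{\ball{e}{k}}\to[0,1]$ such that any $\nu\in\calC$ and $\rho\in\calF(K)$ satisfy
\[ \abs[\Big]{\int\psi\,d\nu-\int\psi\,d\rho}\geq\varepsilon \]
for at least one of them. Choose $\lambda\in(0,1)$ with $\abs{\ball{e}{k}}(1-\lambda)\leq\varepsilon/2$, and then set
\[ R=\Big\lfloor\frac{\log n}{10\log(2r)}\Big\rfloor,\qquad\gamma=\min\Big\{\frac1{10},\ \frac{\log(1/\lambda)}{20\log(2r)}\Big\}. \]
Write $\mb x=\mb x_n$ and $D=\sens(\mb x)\leq n^\gamma$. All forests below have at most $N=O(n^{1/10})$ vertices, where constants may now depend on $k$. Thus
\begin{equation}
\label{eqn:small}
\lambda^RD\to0\qquad\text{and}\qquad N^2(D+N^3)/n\to0.
\end{equation}

Declare each edge of the two trees open with probability $\lambda$, independently of everything else. For $g$ in the first tree, let $E_g$ be the part of the open cluster of $g$ which lies in $\ball{g}{R}$. Put
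\[ \xi_g=\mb x(\sigma_{E_g})_{\ell(g)}. \]
For each fixed $\sigma$, the law $\rho_\sigma$ of $(\xi_g)_{g\in G}$ is a factor of iid.

Fix one of the functions $\psi$, and let
\[ \Psi(\tau,v)=\psi\big((\mb x(\tau)_{\tau(g)v})_{g\in\ball{e}{k}}\big),\qquad A(\tau)=\frac1n\sum_v\Psi(\tau,v)=\int\psi\,dP^\tau_{\mb x(\tau)}. \]
It is enough to prove that
\begin{equation}
\label{eqn:goal}
\PP_\sigma\Big(\abs[\Big]{A(\sigma)-\int\psi\,d\rho_\sigma}\geq\varepsilon\Big)\to0.
\end{equation}

Let $E$ be the part in $\ball{e}{R+k}$ of the cluster which $e$ would have if all edges of $\ball{e}{k}$ were open. We compare both terms in \eqref{eqn:goal} with
\[ A'(\sigma)=\EE\big[\Psi(\sigma_E,\ell(e))\,\big|\,\sigma\big]. \]

\subsection{Nearby vertices agree}

Fix $g\in\ball{e}{k}$. For $R\leq j\leq R+2k$ let $E^{(j)}$ be the part of $E$ in $\ball{g}{j}$, so that $E^{(R+2k)}=E$. The tree $E^{(j+1)}$ is obtained from $E^{(j)}$ by adding leaves, and any particular leaf is added with probability at most $\lambda^{j-2k}$. Apply Lemma \ref{lem:leaves} given the percolation, and then average using \eqref{eqn:totalinfluence}. This gives
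\[ \EE\abs[\big]{\mb x(\sigma_{E^{(j)}})_{\ell(g)}-\mb x(\sigma_{E^{(j+1)}})_{\ell(g)}}^2\leq\lambda^{R-2k}D+O(N^3/n)\to0. \]
Hence $\mb x(\sigma_{E^{(R)}})_{\ell(g)}-\mb x(\sigma_E)_{\ell(g)}\to0$ in $L^2$.

With probability at least $1-\varepsilon/2$, independently of $\sigma$, all edges of $\ball{e}{k}$ are open. In that case $E^{(R)}=E_g$ for every $g\in\ball{e}{k}$. Moreover $\sigma_E(g)\ell(e)=\ell(g)$ whenever $\ell$ is injective on $E$. Since $\psi$ is Lipschitz with values in $[0,1]$, we get
\begin{equation}
\label{eqn:near}
\abs[\Big]{A'(\sigma)-\int\psi\,d\rho_\sigma}\leq\frac\varepsilon2+\eta_n(\sigma),
\end{equation}
where $\eta_n\geq0$ and $\EE\eta_n\to0$.

\subsection{The planted vertex is typical}

It remains to show that $A-A'\to0$ in $L^2$. We do this by planting twice.

Let $E_1,E_2$ be subtrees of different copies of the Cayley tree, and let $g$ be a vertex of $E_1$. Grow $E_2$ from a single vertex, one edge at a time. By Lemma \ref{lem:leaves}, the triangle inequality in $L^2$, and \eqref{eqn:small},
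\begin{equation}
\label{eqn:far}
\EE\abs[\big]{\mb x(\sigma_{E_1})_{\ell(g)}-\mb x(\sigma_{E_1\cup E_2})_{\ell(g)}}^2=O\big(N^2(D+N^3)/n\big)\to0.
\end{equation}
Taking $E_1$ to be a single vertex and $E_2=E$ shows that
\[ \frac1n\EE\norm{\mb x(\sigma)-\mb x(\sigma_E)}_2^2\to0. \]
Also, all but $O(N)$ points $v$ satisfy $\sigma(g)v=\sigma_E(g)v$ for every $g\in\ball{e}{k}$. So $A(\sigma)-A(\sigma_E)\to0$ in $L^1$. By Lemma \ref{lem:plant}(2),
\[ \EE[AA']=\EE\big[A(\sigma_E)\,\Psi(\sigma_E,\ell(e))\big]+o(1)=\EE[A^2]+o(1). \]

Next let $\tilde e$ and $\tilde E$ be the counterparts of $e$ and $E$ in the second tree. The two plantings are independent given $\sigma$. Using \eqref{eqn:far} and then Lemma \ref{lem:plant}(2),
\begin{align*}
\EE[(A')^2]&=\EE\big[\Psi(\sigma_E,\ell(e))\,\Psi(\sigma_{\tilde E},\ell(\tilde e))\big]\\
&=\EE\big[\Psi(\sigma_{E\cup\tilde E},\ell(e))\,\Psi(\sigma_{E\cup\tilde E},\ell(\tilde e))\big]+o(1)\\
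&=\EE[A^2]+o(1).
\end{align*}
Therefore $\EE[(A-A')^2]\to0$. With \eqref{eqn:near} this gives \eqref{eqn:goal}. \qed

\subsection{Proof of Corollary \ref{cor:poly}}

We first check that if the coordinates of $\mb p$ have degree at most $m\geq1$, then
\begin{equation}
\label{eqn:polysens}
\sens(\mb p)\leq\frac{16rm}n\EE\norm{\mb p}_2^2.
\end{equation}
Fix $s\in S^\pm$ and the permutations assigned to the other generators. As a function of $\pi=\sigma(s)$, each real coordinate $p$ of $\mb p$ lies in the span of the functions $\mb 1\{\pi\mb a=\mb b\}$ with $\mb a,\mb b\in[n]^m$. Under right translation, this span is a quotient of a direct sum of copies of the permutation representation on $[n]^m$.

Consider the self-adjoint element $\mathcal L=1-\EE_{a,u}(a\ u)$ of the group algebra. A random transposition moves a given $m$-tuple with probability at most $2m/n$. So the eigenvalues of $\mathcal L$ in the permutation representation, and hence on the span, are at most $4m/n$. It follows that
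\[ \EE_{\pi,a,u}\abs[\big]{p(\pi)-p(\pi\circ(a\ u))}^2=2\langle p,\mathcal Lp\rangle\leq\frac{8m}n\EE p^2. \]
Summing over coordinates and over $s$ gives \eqref{eqn:polysens}.

Let $K$ be the convex hull of $\A$. Rounding to a nearest point of $\A$ is continuous at the points of $\A$, so $\calF(K)\cap\Prob(\A^G)=\calF(\A)$. Thus $\calC$ has a closed neighborhood $\calC'$ in $\Prob(K^G)$ which is disjoint from $\calF(K)$. Let $\mb x_n$ be the nearest-point projection of $\mb p_n$ onto $K^n$. Projection does not increase distances, so $\sens(\mb x_n)\leq16rn^{2\gamma}$. For small enough $\gamma$, the event in the corollary implies that $\mb x_n(\sigma)\in\Omega(\sigma,\calC')$, and Theorem \ref{thm:C} applies to $\calC'$ and $\mb x_n$. \qed

\section{Proof of Lemma \ref{lem:adapter}}
\label{sec:adapter}

We write $x$ for symbols traveling inward and $y$ for symbols traveling outward.

\subsection{The construction}

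Define numbers $w(h)\in[0,1]$ and $c(y\mid h)$ recursively by $w(\varnothing)=1$ and
\[ c(y\mid h)=\min\big\{w(h)\kappa(y\mid h),\ q(y\mid h)\big\},\qquad w(h,x,y)=\frac{c(y\mid h)}{q(y\mid h)}, \]
with the convention $0/0=0$.

The adapter starts out \emph{connected}. While it is connected, the histories on its two sides are equal. Once it disconnects, it stays disconnected. In each round it acts as follows.
\begin{itemize}
\item \emph{Inward.} If it is connected at the start of the round, it relays the outer machine's symbol. Otherwise it sends a sample from $p(\,\cdot\mid h)$, where $h$ is the inner history.
\item \emph{Outward.} If it is connected, the history is $h$, and the inner machine offers $y$, then it relays $y$ with probability
\[ \frac{c(y\mid h)}{w(h)\kappa(y\mid h)} \]
and otherwise disconnects. If it disconnects now or did so earlier, it sends a sample from the law proportional to $q(\,\cdot\mid h)-c(\,\cdot\mid h)$, where $h$ is the outer history. If this difference vanishes identically, it sends an arbitrary symbol.
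\end{itemize}

\subsection{The two behaviors}

Suppose that the outer machine has behavior $p$, and fix the sequence of symbols offered from inside. Given the inner history $h$, the next inward symbol has law $p(\,\cdot\mid h)$ whether or not the adapter is connected. This proves (1).

Suppose instead that the inner machine has behavior $\kappa$, and fix the sequence of symbols arriving from outside. For a history $h$ consistent with this sequence, let $Q(h)$ be the product of the $q$-probabilities of its outward symbols. We claim that
\begin{align*}
\PP(\text{outer history is }h)&=Q(h),\\
\PP(\text{outer history is }h,\ \text{still connected})&=w(h)Q(h).
\end{align*}
Assume this for $h$. Given that the adapter is connected with history $h$, the next offer has law $\kappa(\,\cdot\mid h)$. So the probability of reaching $h$ and then relaying $y$ is $Q(h)c(y\mid h)$. The rest of the probability of $h$ is
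\[ Q(h)\Big(1-\sum_yc(y\mid h)\Big), \]
and of this the amount $Q(h)\big(q(y\mid h)-c(y\mid h)\big)$ goes to $y$. Both formulas therefore hold after one more round. The first of them is (2).

\subsection{Transparency}

Now attach both machines. By the second formula above, the probability of finishing connected with complete history $h$ is $(p\otimes q)(h)\,w(h)$. For $h$ in the support of $p\otimes\kappa$ put
\[ L_j=\prod_{i<j}\frac{\kappa(y_i\mid h_i)}{q(y_i\mid h_i)}\in(0,\infty],\qquad L^*=\max_{0\leq j\leq m+1}L_j, \]
so that $L_0=1$. If $L^*$ is finite, the recursion reads
\[ w(h_{j+1})=\min\{w(h_j)L_{j+1}/L_j,\ 1\}, \]
and its solution is $w(h_j)=L_j/\max_{i\leq j}L_i$. Hence
\[ (p\otimes q)(h)\,w(h)=(p\otimes\kappa)(h)/L^*. \]
This also holds when $L^*=\infty$, since then both sides vanish. So the probability of disconnecting is
\[ \EE_{p\otimes\kappa}\big[1-1/L^*\big]=\int_0^1(p\otimes\kappa)(\mathcal E_t)\,dt,\qquad\text{where }\mathcal E_t=\{1/L^*<1-t\}. \]

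Split $\mathcal E_t$ according to the first $j$ with $1/L_j<1-t$ and the history $h_j$. On each piece, the mass of $p\otimes q$ is at most $1-t$ times the mass of $p\otimes\kappa$. Therefore
\[ t\,(p\otimes\kappa)(\mathcal E_t)\leq(p\otimes\kappa)(\mathcal E_t)-(p\otimes q)(\mathcal E_t)\leq\theta. \]
The adapter thus disconnects with probability at most
\[ \int_0^1\min\{1,\theta/t\}\,dt=\theta\big(1+\log\tfrac1\theta\big), \]
which proves (3). \qed

\end{document}
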